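\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\providecommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheoremstyle{head}{}{}{\bfseries}{}{}{}{.5em}{}
\theoremstyle{head}
\newtheorem{heading}[theorem]{}

\begin{document}

{\bf\large Quaternionic hyperbolic reflection groups in every dimension}
\par\vspace{.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
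\end{center}
{\small Abstract: Let $\OO$ be a maximal order in the rational quaternion algebra ramified at
$3$ and $\infty$. For every $n\geq 2$ we write down $n+2$ roots of the self-dual $\OO$-lattice of
signature $(n,1)$ and prove that the reflections in them generate the whole automorphism group of the
lattice. So quaternionic hyperbolic space of every dimension carries a discrete reflection group of
finite covolume. For real hyperbolic space this is known to be false. The proof compares the cusps of
the lattice with those of its Kneser neighbors at the prime $2$, and needs no machine computation.\\
{\it keywords:} quaternionic hyperbolic reflection group, Lorentzian lattice, Coxeter diagram,
Kneser neighbors, strong approximation.}

\section{Introduction}

Let $\omega=(-1+\sqrt3\,j)/2$ and let $\OO$ be the ring of quaternions generated by $\omega$ and $i$.
Fix $n\geq 2$. Let $\Lambda=\OO^{n-1}$ with its standard Hermitian form, let $H$ be the rank $2$ lattice with
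Gram matrix $\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$, and put $L=\Lambda\oplus H$.
The group $\Aut(L)$ acts on the quaternionic hyperbolic space $\HH H^n$ with finite covolume \cite{bhc}.

Discrete reflection groups of finite covolume on real hyperbolic space exist only in bounded dimension.
Vinberg \cite{vinberg} showed that the arithmetic ones stop below dimension $30$, and Prokhorov
\cite{prokhorov} and Khovanskii \cite{khovanskii} showed that all of them stop below $996$. See
\cite{gz} for recent work on the bound. Allcock \cite{dja:new,dja:Leech} constructed quaternionic
examples from Lorentzian lattices over the Hurwitz integers. The largest comes from the Leech lattice and acts on
$\HH H^7$, and we know of no published example of higher dimension. Basak \cite{tb:ql} proved that this
group is generated by the reflections in a diagram of $14$ roots, and asked whether other Lorentzian lattices
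behave in a similar way. More lattices attached to diagrams are studied in \cite{bm}. The arguments of
\cite{dja:new,dja:Leech,tb:ql} follow Conway \cite{conway}. They need a definite lattice of very small
covering radius, so they are confined to small dimensions.

Our main result is that the groups themselves are not so confined. We prove in Theorem \ref{main} that
{\it for every $n\geq2$, the reflections in the $n+2$ roots of Fig.~\ref{fig} generate $\Aut(L)$.}
Thus $\HH H^n$ has a reflection group of finite covolume for every $n$. It also follows that
$\Aut(L)$ is generated by seven elements, however large $n$ is, and that $\HH H^n/\Aut(L)$ is simply connected.

The proof goes as follows. Join two cusps of $L$ when their primitive null vectors have unit inner product.
The group $R$ generated by our reflections is the stabilizer of one component of this graph. In Section
\ref{nbrs} we match the components of the same type with those of each neighbor of $L$ at the prime $2$, and
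show that the matching is trivial around every loop of neighbors. This makes the larger group
$\Aut(L[\frac12])$ act on the set of these components. With $2$ inverted, strong approximation applies even to
definite lattices, and it yields a simple set of generators for $\Aut(L[\frac12])$. Each of them fixes our
component. So $\Aut(L)$ fixes it too, and $R=\Aut(L)$.

Several ingredients are borrowed. The use of Heisenberg translations and the height reduction in Section
\ref{gens} follow \cite{conway,dja:Leech,tb:ql}. Neighbors are due to Kneser \cite{kneser}, and the
dictionary in \ref{symp} is Shimura's \cite{shimura}. Extending an action from the integral group to the
group with a prime inverted, by gluing over the graph of lattices, is modeled on Ihara's
amalgam theorem \cite{serre}.

\section{Preliminaries}

\begin{heading}Notation\end{heading}
Definite lattices are positive definite here, so our signs are opposite to those of \cite{tb:ql}.
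\begin{tabbing}
$\Pi(M)$XXX\=\kill
$\theta$, $\pi$ \> $\omega-\bar\omega=\sqrt3\,j$ and $1+i$\\
$\EE$ \> the Eisenstein integers $\ZZ[\omega]$\\
$\OO^0$ \> the elements of $\OO$ with real part zero\\
$\rho$, $\rho'$ \> the null vectors $(0;0,1)$ and $(0;1,0)$ of $L$\\
$\phi_r^u$ \> the $u$-reflection in $r$\\
$\LL$ \> the set of self-dual lattices $M\subset L\otimes\QQ$ with $M[\frac12]=L[\frac12]$\\
$\Pi(M)$ \> the set of components of the graph of standard cusps of $M$\\
$\GG$ \> $\Aut(L[\frac12])$
\end{tabbing}

\begin{heading}The ring $\OO$\label{ring}\end{heading}
We have $i\omega=\bar\omega i$ and $\OO=\EE\oplus\EE i$. This is a maximal order in the algebra
$B=\OO\otimes\QQ$, which is ramified at $3$ and $\infty$. As a Euclidean lattice $\OO$ is the orthogonal sum
of two hexagonal lattices, so every real quaternion is within squared distance $2/3$ of $\OO$. Hence
one-sided ideals are principal, and finitely generated torsion-free modules are free. The trace
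$\alpha\mapsto\alpha+\bar\alpha$ maps $\OO$ onto $\ZZ$, with kernel $\OO^0=\ZZ\theta\oplus\EE i$.
There are $12$ units, six in $\EE$ and six in $\EE i$, and $-\omega$ and $i$ generate them. The elements of
norm $2$ are the products $u\pi u'$ with $u,u'$ units.

Let $\OO$ act on the left on $\FF_4=\EE/2\EE$, with $\EE$ acting by multiplication and $i$ by $x\mapsto x^2$. This
identifies $\OO/2\OO$ with the ring of $\FF_2$-linear maps of $\FF_4$. We shall use two facts.
\begin{itemize}
\item[(F1)] For nonzero $x,x'\in\FF_4$, equal or not, some unit $\iota\in\EE i$ has $\iota x=x'$.
\item[(F2)] The elements of norm $2$ act with rank one, and every map of rank one arises so.
\end{itemize}
The first is clear. For the second, $\pi$ has rank one, the units permute the nonzero elements transitively, and a rank
one map over $\FF_2$ is determined by its kernel and image.

\begin{heading}Lattices and cusps\label{cusps}\end{heading}
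Lattices are right $\OO$-modules, with $\ip{m\alpha}{m'\beta}=\bar\alpha\ip{m}{m'}\beta$ and norm
$\abs{m}^2=\ip mm$. Let $e_1,\dots,e_{n-1}$ be the orthonormal basis of $\Lambda$. We write
$(\lambda;\mu,\eta)$ for $\lambda+\rho'\mu+\rho\eta$, so that
\[
\ip{(\lambda;\mu,\eta)}{(\lambda';\mu',\eta')}=\ip{\lambda}{\lambda'}+\bar\mu\eta'+\bar\eta\mu'.
\]
A {\it cusp} is a line $[\sigma]=\sigma B$ spanned by a null vector of $L\otimes\QQ$. Let $M\in\LL$. When we
speak of a cusp $[\sigma]$ of $M$, we take $\sigma$ to be a generator of $[\sigma]\cap M$. Put
\[
h_M([\sigma],[\sigma'])=\abs{\ip{\sigma}{\sigma'}}^2 .
\]
For distinct cusps this is a positive integer. We call them {\it adjacent in $M$} if it equals $1$.
Every cusp is adjacent to another. Indeed, self-duality gives $m\in M$ with $\ip\sigma m=1$, and $m+\sigma k$ is null
if $k$ has trace $-\abs m^2$.

For adjacent cusps we always scale so that $\ip{\sigma}{\sigma'}=1$. This fixes the pair up to a common unit, and
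\begin{equation}\label{split}
M=K\oplus\sigma'\OO\oplus\sigma\OO,
\end{equation}
where $K$ is the orthogonal complement of $\sigma,\sigma'$. The cusps adjacent to $[\sigma]$ are then those of the vectors
\begin{equation}\label{adj}
\sigma'+\lambda+\sigma k,\qquad \lambda\in K,\quad k\in\OO,\quad k+\bar k=-\abs\lambda^2 .
\end{equation}
We call $[\sigma]$ {\it standard} if $K\cong(\sigma^\perp\cap M)/\sigma\OO$ has an orthonormal basis
$f_1,\dots,f_{n-1}$. Such a basis is unique up to order and units. A cusp adjacent to a standard cusp is standard.
Let $\Pi(M)$ be the set of connected components of the adjacency graph on the standard cusps of $M$.

\begin{heading}Reflections\end{heading}
For a vector $r$ of positive norm and a unit $u\neq1$, the $u$-{\it reflection} in $r$ is
\[
\phi_r^u(m)=m-r(1-u)\ip rm/\abs r^2 .
\]
By a {\it root} we mean a vector of $L$ of norm $1$ or $2$. By the reflections in a root we mean all the $\phi_r^u$
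if the norm is $1$, and the reflection with $u=-1$, written $\phi_r$, if the norm is $2$. They preserve $L$.

\begin{heading}The symplectic model\label{symp}\end{heading}
Let $p\neq3$ be a prime, and write a subscript $p$ for completion. Then $\OO_p\cong M_2(\ZZ_p)$, and conjugation
becomes the adjugate. For a lattice $M\subset L\otimes\QQ$ put $M^\flat=M_p\otimes_{\OO_p}\ZZ_p^2$, with the alternating form
\[
(m\otimes\xi,\,m'\otimes\xi')=\det(\xi,\ip m{m'}\xi').
\]
An element of $M_p$ is the same thing as a linear map $\ZZ_p^2\to M^\flat$. The lattices that agree with $L$ away
from $p$ correspond bijectively to the $\ZZ_p$-lattices in the symplectic space $L^\flat\otimes\QQ_p$ of dimension $2n+2$.
The correspondence preserves inclusions and duals, and index $q^2$ becomes index $q$. For every $p$, including $3$, a free
self-dual $\OO_p$-lattice is determined up to isometry by its rank. See \cite{shimura} for these facts.

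For $p=2$ and $M\in\LL$ we get a symplectic $\FF_2$-space
\[
V(M)=M^\flat/2M^\flat=M\otimes_\OO\FF_4 .
\]
It pairs with $M$ by $\ip m{m'\otimes x}=\ip m{m'}x\in\FF_4$.

\section{The $n+2$ node diagram}

\begin{heading}The roots\end{heading}
Our roots are
\begin{align*}
a_1&=(0;1,1), & a_2&=(0;1,1+i), & b&=(e_1;0,1),\\
c_s&=(e_s-e_{s+1};0,0)\quad(1\leq s\leq n-2), & d&=(e_{n-1};0,0).
\end{align*}
The roots $b$ and $d$ have norm $1$ and the others have norm $2$. In Fig.~\ref{fig} two roots are joined when they
are not orthogonal. For $n=2$ there are no $c_s$, and $b$ is joined to $d$. Let $R$ be the group generated by the
reflections in these roots.
\begin{figure}[ht]
\centerline{\xymatrix@R=8pt{
a_1\ar@{-}[dr]\ar@{--}[dd] & & & & & \\
 & b\ar@{-}[r] & c_1\ar@{-}[r] & \cdots\ar@{-}[r] & c_{n-2}\ar@{-}[r] & d\\
a_2\ar@{-}[ur] & & & & &
}}
\caption{Solid edges have inner product $\pm1$, and $\ip{a_1}{a_2}=2+i$.}\label{fig}
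\end{figure}

\begin{heading}The linear relation\end{heading}
The roots $b,c_s,d$ form an affine diagram with null vector $\rho=b-\sum c_s-d$. The one linear relation
among the $n+2$ roots is $a_2=a_1+\rho i$.

\section{The group generated by the diagram}\label{gens}

\begin{heading}The Heisenberg group\end{heading}
For $\lambda\in\Lambda$ and $k\in\OO$ with $k+\bar k=-\abs\lambda^2$, the {\it translation} $T_{\lambda,k}$ fixes $\rho$,
sends $\rho'$ to $(\lambda;1,k)$, and sends $m\in\Lambda$ to $m-\rho\ip\lambda m$. For a unit $u$, let
$S_u(\lambda;\mu,\eta)=(\lambda;u\mu,u\eta)$. Then
\begin{equation}\label{heis}
T_{\lambda,k}T_{\lambda',k'}=T_{\lambda+\lambda',\,k+k'-\ip\lambda{\lambda'}},\qquad
S_uT_{0,z}S_u^{-1}=T_{0,uz\bar u}.
\end{equation}
Let $P$ be the stabilizer of $[\rho]$ in $\Aut(L)$. By \eqref{adj}, the translations act simply transitively on the cusps
adjacent to $[\rho]$. So each element of $P$ is a product of a translation, an element of $\Aut(\Lambda)$ and
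some $S_u$. The reflection $w=\phi_{a_1}$ fixes $\Lambda$ and interchanges $\rho$ with $-\rho'$.

\begin{lemma}\label{stab}
The group $R$ is generated by $P$ and $w$. It is the stabilizer in $\Aut(L)$ of the component $C_0\in\Pi(L)$
containing $[\rho]$.
\end{lemma}
\begin{proof}
We first show that $P\subset R$. The reflections in the $c_s$ and $d$ generate the monomial group $\Aut(\Lambda)$. Since
$b=T_{-e_1,\omega}(e_1)$, the product $\phi_b^{-\omega}(\phi_{e_1}^{-\omega})^{-1}$ is a translation
$T_{e_1\bar\omega,k}$ with $k\in\EE$. Conjugating by $\Aut(\Lambda)$ and multiplying, we find in $R$ a translation by
each $\lambda\in\Lambda$. By \eqref{heis}, commutators of these give $T_{0,z}$ for all $z\in\ZZ\theta+2\EE i$. In
particular $R$ contains every $T_{\lambda,k}$ with $\lambda\in e_1\EE$ and $k\in\EE$.

The element $w\,T_{-e_1\bar\omega,\bar\omega}^{-1}\,w\,T_{e_1,\omega}\,w$ of $R$ sends $\rho$ to $-\rho\omega$. It fixes
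$e_2,\dots,e_{n-1}$ and its matrix has entries in $\EE$, so its translation factor is one of those just found. Hence
$S_{-\omega}\in R$.

Put $Z=T_{0,i}$, so that $Z^2\in R$ and $ZwZ^{-1}=\phi_{a_2}$. On the coordinates $(\mu,\eta)$ the element $wZ$ acts by
$\bigl(\begin{smallmatrix}-i&-1\\-1&0\end{smallmatrix}\bigr)$, whose cube is $-i$. Therefore
\[
S_{-i}Z^{-3}=(wZ)^3Z^{-3}=w\,(ZwZ^{-1})\,(Z^2wZ^{-2})\in R .
\]
So $g=S_{-i}Z$ lies in $R$, and so does $g^{-1}S_\omega gS_\omega=T_{0,(\omega-1)i}$. Its conjugates under $S_\omega$
give $T_{0,z}$ for $z\in(\omega-1)\EE i$. As $\omega-1$ is prime to $2$, we get $T_{0,z}$ for all $z\in\OO^0$. Thus
$R$ contains all translations, and then also $S_{-i}$. This proves $P\subset R$.

Each generator of $R$ lies in $P$ or is $P$-conjugate to $w$, so $R=\langle P,w\rangle$. Now $P$ is transitive on the edges at
$[\rho]$ and $w$ reverses one of them. So the $R$-orbit of $[\rho]$ is $C_0$. Since $R$ contains $P$, it is the whole
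stabilizer of $C_0$.
\end{proof}

\begin{lemma}\label{base}
If $n=2$, then $R$ is transitive on cusps and $R=\Aut(L)$.
\end{lemma}
\begin{proof}
The root $(0;1,-\omega)$ is orthogonal to the null vector $(e_1;1,\bar\omega)$, whose cusp lies in $C_0$. So its reflections
lie in $R$. By translating, the same holds for every root $r=(\lambda;1,k)$ of norm $1$.

Represent a cusp other than $[\rho]$ by a null vector $m=(l;1,\eta)\in L\otimes\QQ$, and put $q=\ip rm$. Applying $\phi_r^u$
multiplies the height $h_L([\rho],[m])$ by $\abs{1-(1-u)q}^2$. The real part of $q$ is $\frac12-A$, where
$A=\frac12\abs{l-\lambda}^2$. We choose $\lambda$ so that $A\leq1/3$. Changing $k$ changes $q$ by an arbitrary element of
$\OO^0$. So we can arrange
\[
q=\tfrac12-A+tj+z,
\]
where $\abs t\leq\sqrt3/2$ and $z$ lies in the Voronoi hexagon of $\EE i$. Then $\abs z^2\leq1/3$.

If $\abs t\geq1/4$, take $u=(1\pm\theta)/2$ with the sign of $t$. The factor is
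\[
A^2+(\sqrt3/2-\abs t)^2+\abs z^2\leq\tfrac19+\tfrac25+\tfrac13<1 .
\]
If $\abs t\leq1/4$, take a unit $u\in\EE i$ with $\abs{z-u/2}\leq1/2$. There is one, because the points $u/2$ are the midpoints of
the sides of the hexagon. The factor is
\[
2\bigl(A^2+t^2+\abs{z-u/2}^2\bigr)\leq2\bigl(\tfrac19+\tfrac1{16}+\tfrac14\bigr)<1 .
\]
So $R$ can reduce the height to zero, which moves the cusp to $[\rho]$. Since $P\subset R$, we are done.
\end{proof}

\section{The cusps of neighboring lattices}\label{nbrs}

\begin{heading}Neighbors\label{nb}\end{heading}
Two lattices $M,M'\in\LL$ are {\it neighbors} if $N=M\cap M'$ has index $4$ in each. In the symplectic model the index
is $2$. So for any sublattice $N$ of index $4$ in $M$ there are exactly three lattices $M,M',M''$ strictly between $N$ and its
dual. They are self-dual, and any two of them meet in $N$. There is a unique nonzero $v\in V(M)$ such that $N$ is the kernel of
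\[
\chi:M\to\FF_4,\qquad\chi(m)=\ip mv ,
\]
and every nonzero $v$ occurs. Note that $\chi(m\alpha)=\bar\alpha\chi(m)$. We keep this notation until \ref{transport}.

We say that a cusp $[\sigma]$ {\it shrinks} from $M$ to $M'$ if $[\sigma]\cap M\not\subset M'$, that is, if
$\chi(\sigma)\neq0$. This condition is the same for $M'$ and $M''$. In that case $M=N+\sigma\OO$. So every vector of
$[\sigma]\cap M'$ pairs integrally with $M$ and lies in $N$. Hence $[\sigma]\cap M'=\sigma\beta\OO$ with $\abs\beta^2=2$.
We say that a cusp {\it grows} in $M'$ if it shrinks from $M'$ to $M$. This gives the following rule.
\begin{equation}\label{rule}
\parbox{.8\textwidth}{To get $h_{M'}$ from $h_M$, multiply by $2$ for each of the two cusps that shrinks, and divide by
$2$ for each that grows.}
\end{equation}

\begin{lemma}\label{companion}
Suppose $[\sigma]$ shrinks from $M$ to $M'$. Then some cusp $[\sigma']$ grows in $M'$ and is adjacent to $[\sigma]$ in both
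lattices. With $M$ split as in \eqref{split}, we have
\[
M'=K\oplus\sigma'\bar\beta^{-1}\OO\oplus\sigma\beta\OO\quad\text{and}\quad v\in\sigma'\otimes\FF_4 .
\]
In particular $[\sigma]$ is standard for $M$ if and only if it is standard for $M'$.
\end{lemma}
\begin{proof}
Take any $[\sigma']$ adjacent to $[\sigma]$ in $M'$. Since $h_M$ is an integer, \eqref{rule} forces $[\sigma']$ to grow and
to be adjacent to $[\sigma]$ in $M$. So both lattices split along the span of $\sigma,\sigma'$ and its orthogonal complement.
The whole index $[M:N]=4$ is used up in the span, so the complements agree. Then $\chi$ vanishes on $K$ and on $\sigma'$,
which gives $v=\sigma'\otimes\chi(\sigma)$.
\end{proof}

\begin{lemma}\label{apex}
Let $[\sigma]$ and $[\sigma']$ be standard cusps, adjacent in $M$, with $v\in\sigma'\otimes\FF_4$. Then they are joined by a path in
the adjacency graph of $M'$, and also in that of $M''$.
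\end{lemma}
\begin{proof}
Write $v=\sigma'\otimes x$. Then $\chi(\sigma)=x$ and $\chi(\sigma')=0$, so $[\sigma]$ shrinks and $[\sigma']$ does not.
By (F2), choose $\gamma$ of norm $2$ with image $\{0,x\}$. For $m\in N$ we have $\ip m{\sigma'}x=0$, so
$\ip m{\sigma'}\gamma\in2\OO$. Thus $\sigma'\gamma/2=\sigma'\bar\gamma^{-1}$ lies in the dual of $N$ but not in $M$. Adjoining it
to $N$ gives a lattice containing $N$ with index $4$, which must be $M'$ or $M''$. So $[\sigma']$ grows in one of them, say $M'$.
By \eqref{rule} it is adjacent to $[\sigma]$ in $M'$.

By (F1), choose a unit $\iota\in\EE i$ fixing $x$, and put $k=\iota-1$. Then $\abs k^2=2$, $k+\bar k=-2$ and $kx=0$. So
\[
\sigma''=\sigma'+f_1k+\sigma k
\]
is null and $v=\sigma''\otimes x$. As above, $[\sigma'']$ grows in $M'$ or in $M''$. Since $h_M([\sigma'],[\sigma''])=2$, these two
cusps cannot grow in the same lattice. So $[\sigma'']$ grows in $M''$ and $[\sigma']$ does not. By \eqref{rule},
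$[\sigma'']$ is adjacent in $M''$ to both $[\sigma]$ and $[\sigma']$.
\end{proof}

The next lemma is the heart of the proof. It takes the place of a covering radius bound, and it works on one coordinate at a time.

\begin{lemma}\label{key}
Let $[\sigma]$ and $[\sigma']$ be standard cusps, adjacent in $M$, that both shrink. Then they are joined by a path in the
adjacency graph of $M'$.
\end{lemma}
\begin{proof}
Put $x=\chi(\sigma)$ and $x'=\chi(\sigma')$. Call the pair {\it even} if $x=x'$ and {\it odd} otherwise. Its {\it weight} is
the number of vectors $f_s$ in the orthonormal basis of $K$ with $\chi(f_s)\neq0$. We use induction on the weight.

Suppose the weight is $0$. By (F1), choose a unit $\iota\in\EE i$ with $\iota x=x'$. The null vector
$\sigma''=\sigma'+\sigma\iota$ is adjacent in $M$ to both $\sigma$ and $\sigma'$, and $v=\sigma''\otimes x$. Two applications of
Lemma \ref{apex} finish this case.

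Now suppose that $y=\chi(f)\neq0$ for one of the basis vectors $f=f_s$. For any $\alpha$ of norm $2$, the vector
\[
\sigma''=\sigma'+f\alpha-\sigma
\]
is null, with $\ip\sigma{\sigma''}=1$ and $\ip{\sigma'}{\sigma''}=-1$. We get orthonormal bases for the complements of the
new pairs $\sigma,\sigma''$ and $\sigma',-\sigma''$ by replacing $f$ with $f-\sigma\bar\alpha$ and with $f+\sigma'\bar\alpha$
respectively. We have
\begin{equation}\label{three}
\chi(\sigma'')=x+x'+\bar\alpha y,\qquad
\chi(f-\sigma\bar\alpha)=y+\alpha x,\qquad
\chi(f+\sigma'\bar\alpha)=y+\alpha x' .
\end{equation}

If the pair is odd, use (F2) to choose $\alpha$ with $\alpha x=\alpha x'=y$. Then $\bar\alpha y=\bar\alpha\alpha x=0$. So
$\chi(\sigma'')=x+x'\neq0$, and $[\sigma'']$ shrinks. The last two terms of \eqref{three} vanish, so both new pairs have smaller
weight and the induction applies.

If the pair is even, use (F2) to choose $\alpha$ with $\bar\alpha y=\omega x$. Then $\chi(\sigma'')=\omega x$. So $[\sigma'']$
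shrinks and both new pairs are odd. Their weights are no larger than the old weight, so they have already been treated.
\end{proof}

\begin{lemma}\label{bypass}
Each $C\in\Pi(M)$ contains a shrinking cusp. Any two shrinking cusps in $C$ are joined in $M$ by a path of shrinking cusps.
\end{lemma}
\begin{proof}
Let $[\sigma]\in C$ be a cusp that does not shrink, and let $[\sigma']$ be adjacent to it. Call $\lambda\in K$ {\it good} if
$\chi(\sigma')+\chi(\lambda)\neq0$. The cusp \eqref{adj} shrinks exactly when $\lambda$ is good. Good vectors exist because
$\chi\neq0$. This proves the first statement.

If $[\sigma']$ does not shrink either, then some $\chi(f_s)\neq0$, and $\sigma'+f_s+\sigma\omega$ gives a shrinking cusp adjacent
to both. So in any path we can separate consecutive cusps that do not shrink. It remains to show that the cusps
\eqref{adj} with $\lambda$ good span a connected subgraph.

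Fix a vector \eqref{adj} lying over $\lambda$. Its inner products with the vectors \eqref{adj} over $\lambda'$ run through all elements
of $\OO$ of trace $-\abs{\lambda-\lambda'}^2$. There are units of trace $0$, $-1$ and $-2$. So it is adjacent to a cusp
over $\lambda'$ whenever $\abs{\lambda-\lambda'}^2\leq2$.

We claim that the cusps over a fixed good $\lambda$ are connected to each other in our subgraph. Adding a unit of $\EE i$ to $k$ gives
an adjacent cusp. To add $\theta$, choose a unit $u$ such that $\lambda+f_1u$ is good. Over it choose $\tau$ with
$\ip\tau{\sigma'+\lambda+\sigma k}=\bar\omega$. Replacing $k$ by $k+\theta$ changes this inner product to $\omega$, so $[\tau]$ is
adjacent to both cusps. These moves generate $\OO^0$, and the claim follows.

Finally we join any two good vectors through good vectors, by steps of norm at most $2$. As a Euclidean lattice, $K$ is the
orthogonal sum of the hexagonal lattices $f_s\EE$ and $f_s\EE i$. In each of them, $\chi$ vanishes on all six minimal vectors
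or on none. Join the two good vectors by steps of norm $1$, taking first the steps on which $\chi$ vanishes. Then no two consecutive
vertices are bad, and $\chi$ is nonzero on both steps at a bad vertex. If these two steps lie in different summands, replace them by their
sum, which has norm $2$. If they lie in the same summand, go around the bad vertex along the hexagon of its six neighbors in that
plane, all of which are good.
\end{proof}

\begin{heading}Transport of components\label{transport}\end{heading}
Define $F_{M,M'}:\Pi(M)\to\Pi(M')$ as follows. Given $C$, choose a cusp in $C$ that shrinks from $M$ to $M'$, and take its component
for $M'$. By Lemmas \ref{companion}, \ref{key} and \ref{bypass}, this is well defined. The definition is compatible with the action of
$\GG$ on lattices and cusps. We have
\begin{equation}\label{triangle}
F_{M',M}\,F_{M,M'}=\mathrm{id},\qquad F_{M',M''}\,F_{M,M'}=F_{M,M''}.
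\end{equation}
To see this, take $[\sigma],[\sigma']\in C$ as in Lemma \ref{companion}. Both lie in $F_{M,M'}(C)$, and $[\sigma']$ shrinks from $M'$ to
$M$ and to $M''$. So both compositions send $C$ to the component of $[\sigma']$. For $M$ this is $C$. For $M''$ it is the
component of $[\sigma]$, by Lemma \ref{apex}.

\begin{lemma}\label{onto}
The stabilizer of $C\in\Pi(M)$ in $\Aut(M)$ maps onto $\Sp(V(M))$.
\end{lemma}
\begin{proof}
Let $v\in V(M)$ be nonzero. By Lemmas \ref{bypass} and \ref{companion}, $v=\sigma'\otimes x$ for some $[\sigma']\in C$. Let
$\iota\in\EE i$ be a unit fixing $x$, and put $z=\theta+\iota\in\OO^0$. The automorphism $m\mapsto m+\sigma'z\ip{\sigma'}m$ fixes
$[\sigma']$, so it preserves $C$. Since $z$ acts on $\FF_4$ with kernel and image $\{0,x\}$, this automorphism induces the transvection in $v$.
Transvections generate the symplectic group.
\end{proof}

\begin{proposition}\label{flat}
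Any two lattices in $\LL$ are joined by a chain of neighbors. The composite of the maps $F$ along a chain depends only on its ends.
\end{proposition}
\begin{proof}
We compute with lattices in the symplectic model and omit the sign $\flat$. Put $\ell(M)=\log_2[L:L\cap M]$. If $M\neq L$,
choose $m\in L\setminus M$ with $2m\in M$, and let $N=\{m'\in M:(m',m)\in\ZZ_2\}$. Then $N+\ZZ_2m$ is a neighbor of $M$ with smaller
$\ell$. So a descending chain leads from $M$ to $L$.

Now let $N$ be any sublattice of index $2$ in $M$, with dual $N^*$. The lattice $(L\cap N^*)+N$ equals its own dual $(L+N)\cap N^*$, so
it is one of $M,M',M''$. This one meets $L$ in $L\cap N^*$, while the other two meet $L$ in $L\cap N$. So two of the three have the
same value of $\ell$, and the third has value one less.

Suppose that $M$ has two different neighbors $M_1,M_2$ with smaller $\ell$. By the last paragraph the lattices $N_s=M\cap M_s$ are
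different. Write $M_s=N_s+\ZZ_2m_s$ with $m_s\in L$. The vector $v_s\in V(M)$ attached to $N_s$ is the class of $2m_s$. So $v_1$ and $v_2$ are
independent, and they are orthogonal because $(m_1,m_2)\in\ZZ_2$. Put
\[
M_3=(N_1\cap N_2)+\ZZ_2m_1+\ZZ_2m_2 .
\]
This lattice is integral, contains $N_1\cap N_2$ with index $4$, and meets $M$ in $N_1\cap N_2$. So it is self-dual and is a
neighbor of $M_1$ and $M_2$. It contains $L\cap M$, $m_1$ and $m_2$, so $\ell(M_3)=\ell(M)-2$. We claim that
\begin{equation}\label{square}
F_{M_1,M_3}\,F_{M,M_1}=F_{M_2,M_3}\,F_{M,M_2}.
\end{equation}

For this we return to $\OO$-lattices. Let $C\in\Pi(M)$, and choose a totally isotropic plane in $V(M)$ that pairs perfectly with
the span of $v_1,v_2$. By Lemma \ref{onto}, this plane is $\sigma\otimes\FF_4$ for some $[\sigma]\in C$. Then $\ip\sigma{v_1}$ and
$\ip\sigma{v_2}$ form a basis of $\FF_4$. So $[\sigma]$ shrinks from $M$ to $M_1$, and $[\sigma]\cap M_1=\sigma\beta\OO$, where
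$\bar\beta$ has rank one and kills $\ip\sigma{v_1}$. It cannot also kill $\ip\sigma{v_2}$. So $\sigma\beta$ lies in $M$ but not in
$N_2$, and hence not in $M_3$. Thus $[\sigma]$ shrinks again from $M_1$ to $M_3$. The same holds with $M_2$ in place of $M_1$.
So both sides of \eqref{square} send $C$ to the component of $[\sigma]$.

By \eqref{square} and induction on $\ell(M)$, all descending chains from $M$ give the same map $F_M:\Pi(M)\to\Pi(L)$. It is a
bijection by \eqref{triangle}. We have $F_{M,M'}=F_{M'}^{-1}F_M$ for all neighbors $M,M'$. This is clear when
$\ell(M)\neq\ell(M')$. When they are equal, $M''$ has smaller $\ell$ and it follows from \eqref{triangle}. The proposition follows.
\end{proof}

\section{Inverting the prime two}

\begin{heading}An action of $\GG$ on $\Pi(L)$\label{action}\end{heading}
By Proposition \ref{flat} we now have bijections $F_{M,M'}$ for all $M,M'\in\LL$. They are compatible with composition and with $\GG$. So
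\[
g*C=F_{gL,L}(gC)
\]
defines an action of $\GG$ on $\Pi(L)$. It extends the usual action of $\Aut(L)$.

Let $\delta\in\GG$ fix $\Lambda$ and send $\rho,\rho'$ to $\rho\pi,\rho'\bar\pi^{-1}$. Then $\delta L$ is a neighbor of $L$. The cusp $[\rho]$
is fixed by $\delta$ and shrinks from $L$ to $\delta L$. So $F_{L,\delta L}(C_0)=\delta C_0$, that is,
\begin{equation}\label{fix}
\delta*C_0=C_0 .
\end{equation}

To find generators for $\GG$ we use the strong approximation theorem \cite[Theorem 7.12]{pr} in the following form.
Let $G$ be a simply connected, absolutely almost simple group over $\QQ$ with $G(\QQ_2)$ noncompact. Then $G(\QQ)$ is dense in the
restricted product of the $G(\QQ_p)$ over the odd primes $p$. The same holds for a semidirect product of such a group with a unipotent group.
We call $m\in L[\frac12]$ {\it primitive} if it is nonzero and $m\OO[\frac12]$ is a direct summand. Every vector is a multiple of a primitive one.

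\begin{lemma}\label{witt}
Each primitive $m\in L[\frac12]$ is $\GG$-equivalent to $m_0=(0;1,k)$, where $k=-\omega\abs m^2$.
\end{lemma}
\begin{proof}
We first work in $L_p$ for an odd prime $p$, and find a null vector $\sigma$ with $\ip\sigma m=1$. The ring $\OO_3$ is local, so for $p=3$
some coordinate of $m$ is a unit. Then one of $\rho$, $\rho'$, $(e_s;1,\omega)$ has unit inner product with $m$, and we rescale it.

For $p>3$ we use \ref{symp}. There $m$ becomes a pair $m_1,m_2$ spanning a direct summand of $L^\flat$. We need $s_1,s_2$ with
$(s_1,s_2)=0$ whose pairings with $m_1,m_2$ form a prescribed invertible matrix. Since $m_1^\perp\cap m_2^\perp$ has rank at least $4$, we can
choose $s_1$ with the right pairings so that $m_1,m_2,s_1$ are independent modulo $p$. Self-duality then gives $s_2$.

Now $\sigma$ and $m-\sigma k$ are null vectors with inner product $1$. Their complement is self-dual, so it is isometric to $\Lambda_p$.
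Hence some $g_p\in\Aut(L_p)$ sends $m$ to $m_0$.

By Witt's theorem, some isometry $g$ of $L\otimes\QQ$ sends $m$ to $m_0$. We may take $g_p=g$ for almost all $p$. Let $G$ be the
stabilizer of $m$ in the isometry group of $L\otimes\QQ$. If $\abs m^2\neq0$, it is a form of $\Sp_{2n}$. Otherwise it is the semidirect product of a form
of $\Sp_{2n-2}$ with a unipotent group. These forms split over $\QQ_2$, because $B$ does. So strong approximation gives $\gamma\in G(\QQ)$ with
$\gamma\in g^{-1}g_p\Aut(L_p)$ for every odd $p$. Then $g\gamma$ lies in $\GG$ and sends $m$ to $m_0$.
\end{proof}

\begin{lemma}\label{sgen}
The group $\GG$ is generated by $R$ and $\delta$.
\end{lemma}
\begin{proof}
Let $\GG'=\langle R,\delta\rangle$. Suppose first that $n=2$, and let $M'$ be a neighbor of $L$. Write it as in Lemma \ref{companion}. By
\ref{ring}, after multiplying $\sigma$ and $\sigma'$ by a unit we may take $\beta=\pi$. By Lemma \ref{base}, some $g\in R$ sends
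$\rho,\rho'$ to $\sigma,\sigma'$. Then $M'=g\delta L$. Since chains of neighbors connect $\LL$, the group $\GG'$ is transitive on $\LL$. It
contains the stabilizer $\Aut(L)=R$, so it equals $\GG$.

Let $n\geq3$. By Lemma \ref{stab}, $R$ contains the corresponding group for the lattice $e_{n-1}^\perp$. So by induction $\GG'$ contains the
stabilizer of $e_{n-1}$ in $\GG$. Conjugating by a permutation, it also contains the stabilizer of $e_1$. Let $g\in\GG$ and write
\[
ge_{n-1}=e_{n-1}\alpha+m,\qquad m\perp e_{n-1}.
\]
By Lemma \ref{witt} for $e_{n-1}^\perp$, we may multiply $g$ on the left by an element of $\GG'$ so that $m\in H[\frac12]$. Now
$ge_{n-1}$ and $e_{n-1}$ are vectors of norm $1$ in $e_1^\perp$. By Lemma \ref{witt} for $e_1^\perp$, a second multiplication makes
them equal. Then $g$ fixes $e_{n-1}$ and lies in $\GG'$.
\end{proof}

\begin{theorem}\label{main}
For every $n\geq2$, the reflections in the $n+2$ roots $a_1,a_2,b,c_1,\dots,c_{n-2},d$ generate $\Aut(L)$. In particular, $\HH H^n$ admits a
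discrete group of finite covolume generated by reflections.
\end{theorem}
\begin{proof}
In the action \ref{action}, the component $C_0$ is fixed by $R$ (Lemma \ref{stab}) and by $\delta$ (equation \eqref{fix}). By Lemma
\ref{sgen} it is fixed by all of $\GG$, and so by $\Aut(L)$. Its stabilizer in $\Aut(L)$ is $R$, by Lemma \ref{stab}. The covolume is
finite because $\Aut(L)$ is an arithmetic subgroup of $\Sp(n,1)$ \cite{bhc}.
\end{proof}

\begin{corollary}
The group $\Aut(L)$ is generated by $n+3$ reflections, and also by at most seven elements. The space $\HH H^n/\Aut(L)$ is simply connected.
\end{corollary}
\begin{proof}
The proof of Lemma \ref{stab} needs only $\phi_{a_1},\phi_{a_2},\phi_b^{-\omega},\phi_d^{-\omega},\phi_d^i$ and the $n-2$ reflections
$\phi_{c_s}$. The latter generate a symmetric group, for which two generators suffice. A discrete group generated by elements with fixed points
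has simply connected quotient, by Armstrong's theorem \cite{armstrong}.
\end{proof}

\begin{heading}Remarks\end{heading}
1. If $K$ is any positive definite self-dual $\OO$-lattice of rank $n-1$, then $K\oplus H\cong L$ by strong approximation
\cite{shimura}. So $\Aut(K\oplus H)$ is generated by reflections, whatever the covering radius of $K$ may be, and even if $K$ has no roots.

2. The choice of ring matters in Lemma \ref{key}. For $\sigma''$ to be null we need $\abs\alpha^2=2$. To lower both weights at once we need
$\alpha$ to be nonzero but singular on the simple module $\FF_4$. Over $\ZZ$ there are no elements of norm $2$, and over the Hurwitz integers they act as zero.
So the proof does not apply to the Hurwitz lattices of \cite{dja:new,dja:Leech,tb:ql}.

3. Our groups are not cocompact. We do not know whether cocompact reflection groups act on $\HH H^n$ for arbitrarily large $n$.

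4. We have found generators but no relations. Nor do we claim that our roots are the closest ones to a Weyl vector, as the $14$ roots of
\cite{tb:ql} are. It would be interesting to have a presentation of $\Aut(L)$ on these generators that is uniform in $n$.

\end{document}
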